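\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\SO}{SO}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\ssm}{\smallsetminus}

\title[Prescribed geodesic submanifolds]{Hyperbolic Manifolds with Prescribed Geodesic Submanifolds}
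\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $n\ge 3$ and any nonnegative integers $a_2,\dots,a_{n-1}$ there is a closed hyperbolic $n$-manifold with exactly $a_k$ closed immersed totally geodesic submanifolds of dimension $k$, for every $k$. One can also prescribe how these submanifolds are nested, or prescribe a finite list of arithmetic manifolds as the maximal ones, up to finite covers. The examples come from regluing arithmetic manifolds along convex cores whose limit sets contain no round circle.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

\noindent Unless stated otherwise, hyperbolic manifolds in this paper are closed, connected, and orientable. A \emph{geodesic submanifold} of a hyperbolic $n$-manifold is the image of a totally geodesic immersion of a closed connected manifold of dimension between $2$ and $n-1$. It is \emph{maximal} if it lies in no larger one. We are concerned with the following question.

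\begin{qtn}\label{qtn:Main}
Which collections of geodesic submanifolds occur in non-arithmetic hyperbolic manifolds?
\end{qtn}

\noindent The basic constraint is finiteness. Fisher, Lafont, Miller, and Stover proved that the hybrids of Gromov and Piatetski-Shapiro \cite{GPS} have finitely many maximal geodesic submanifolds \cite{FLMS}. This was extended to all non-arithmetic manifolds by Margulis--Mohammadi in dimension $3$ \cite{MM} and by Bader--Fisher--Miller--Stover in general \cite{BFMS}. We prove a converse: the number and the dimensions of the maximal geodesic submanifolds are otherwise unconstrained.

\medskip

The finiteness theorems do not identify the submanifolds. In dimension $3$ one can sometimes do so using trace fields. Le and Palmer found cusped $3$-manifolds with exactly $k$ geodesic surfaces for each $k\ge1$ \cite{LP}, answering \cite[Qn.\ 5.4]{BFMS}. If the curvature may vary, Filip, Fisher, and Lowe obtain exactly $k$ geodesic hypersurfaces by perturbing the metric \cite{FFL}. Neither method applies to hyperbolic manifolds of higher dimension. There the standard non-arithmetic constructions \cite{GPS, AgolSys, BT} glue along arithmetic geodesic hypersurfaces, which themselves contain infinitely many geodesic submanifolds. We have not found in the literature a non-arithmetic manifold of dimension at least $4$ whose geodesic submanifolds have been determined. Our first result is the following.

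\begin{thm}\label{thm:Count}
Let $n\ge3$, and let $a_2,\dots,a_{n-1}$ be nonnegative integers. There are infinitely many pairwise incommensurable hyperbolic $n$-manifolds with exactly $a_k$ geodesic submanifolds of dimension $k$ for each $k$.
\end{thm}

This counts all geodesic submanifolds, maximal or not. At the other extreme, the maximal submanifolds can be arithmetic manifolds chosen in advance. Call a quadratic space $(V,q)$ over a totally real field $K\ne\Q$ \emph{admissible} if it has signature $(n,1)$ under a given embedding $K\subset\R$ and is definite under the others.

\begin{thm}\label{thm:Arith}
Let $(V,q)$ be admissible of signature $(n,1)$, $n\ge3$. Let $W_1,\dots,W_r$ be $K$-subspaces of signature $(k_i,1)$ with $2\le k_i\le n-1$, repetitions allowed. There are infinitely many pairwise incommensurable hyperbolic $n$-manifolds with exactly $r$ maximal geodesic submanifolds $N_1,\dots,N_r$, where $N_i$ is an arithmetic manifold in the commensurability class defined by $q|_{W_i}$. The $N_i$ are embedded and disjoint.
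\end{thm}

Theorem \ref{thm:Count} is a special case of a result that also prescribes inclusions. An \emph{$n$-forest} is a finite, possibly empty, partially ordered set $F$ in which the elements above any given element form a chain, together with a strictly increasing function $\dim:F\to\{2,\dots,n-1\}$. Our main result is:

\begin{thm}\label{thm:Main}
Let $(V,q)$ be admissible of signature $(n,1)$, $n\ge3$, and let $F$ be an $n$-forest. There are infinitely many pairwise incommensurable hyperbolic $n$-manifolds $M$ with $\pi_1(M)<\SO(q,K)$ whose geodesic submanifolds, ordered by inclusion and graded by dimension, form a copy of $F$. They are all embedded, and any two are nested or disjoint.
\end{thm}

\medskip

Like the inbred manifolds of Agol \cite{AgolSys} and Belolipetsky--Thomson \cite{BT}, our examples are made from pieces of commensurable arithmetic manifolds. However, we cannot cut along geodesic hypersurfaces, since these would survive the regluing. We cut along \emph{thin walls}, that is, convex cocompact subgroups whose limit set separates the sphere at infinity but contains no round circle. There are three ingredients.

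The first, proved in \S\ref{sec:Sep}, is `Wall Separation'. From any periodic family of walls one can select, in a finite cover, walls that are far apart and still cross every circle that the family crossed, apart from the circles contained in a wall. We use it to construct a thin wall, and then a disjoint family of thin walls crossing every circle. The idea of working in a quotient where the walls become compact comes from Agol's proof of the virtual Haken conjecture \cite{AgolVH}.

The second, in \S\ref{sec:Filter}, is the construction of a `filter'. We reglue along a random set of thin walls, so that the $p$-adic height of a subspace can always be increased by moving along any geodesic plane. On a closed submanifold the height would have a maximum, so no geodesic submanifold can pass through a filter.

The third, in \S\ref{sec:Proofs}, is an embedding theorem that can be iterated. It places given reglued manifolds in a reglued manifold of higher dimension, and surrounds them with filters so that no other geodesic submanifold appears. Kolpakov, Riolo, and Slavich earlier embedded gluings along geodesic hypersurfaces piece by piece \cite{KRS}, without control over the other submanifolds.

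\medskip

We do not treat cusped manifolds, or patterns in which geodesic submanifolds cross one another. Our lattices contain Zariski dense subgroups of arithmetic lattices, so they do not settle the question of Gromov and Piatetski-Shapiro on subarithmetic subgroups \cite[Qn.\ 0.4]{GPS}.

\section{Background on lattices, walls, and regluing}\label{sec:Back}

This section fixes notation, states the results we quote, and collects some elementary geometry. Stabilizers are denoted by subscripts.

\subsection{Arithmetic lattices}

Let $(V,q)$ be admissible of signature $(n,1)$, $n\ge2$. Let $G$ be the identity component of $\SO(q,\R)$, acting on $\Hy^n$, and put $G(K)=G\cap\SO(q,K)$. Fix an $\mathcal O_K$-lattice $L\subset V$. By an \emph{arithmetic lattice} we mean a torsion-free subgroup of finite index in the stabilizer of $L$ in $G(K)$. It is cocompact and is commensurated by $G(K)$. By weak approximation, $G(K)$ is dense in $G\times\SO(q,K_\fp)$ for every prime $\fp$.

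A $K$-subspace $W$ of signature $(k,1)$ determines a $k$-dimensional subspace $\Hy_W\subset\Hy^n$. We regard its group $G_W$ as the subgroup of $G$ acting trivially on $W^\perp$. If $\Ga$ is an arithmetic lattice for $V$, then $\Ga\cap G_W$ is one for $W$.

\subsection{Results from dynamics and group theory}

Circles and spheres in $\partial\Hy^n$ are always round, and a \emph{plane} is a totally geodesic copy of $\Hy^2$. Given a cocompact lattice $\Ga$, a sphere of positive dimension is \emph{periodic} if its stabilizer acts cocompactly on its convex hull. We allow $\partial\Hy^n$ itself.

\begin{thm}\label{thm:Ratner}
Let $\Ga<G$ be a cocompact lattice. The closure of the $\Ga$-orbit of a circle is the set of all circles contained in the translates of one periodic sphere. Every closed $\Ga$-invariant set of circles is a finite union of sets of this form. Consequently, every decreasing sequence of closed invariant sets of circles stabilizes.
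\end{thm}

The first statement is due to Ratner and Shah \cite{Ratner, Shah}. The second follows from Mozes--Shah \cite{MS}. See \cite[\S5]{FLMS} and \cite[\S1]{LO} for the translation to geometry. For the third, note that passing to a proper closed invariant subset lowers, in lexicographic order, the numbers of orbits of maximal periodic spheres of each dimension.

We call a hyperbolic group \emph{virtually special} if it is virtually compact special in the sense of Haglund and Wise.

\begin{thm}\label{thm:Special}
\begin{enumerate}
\item Arithmetic lattices as above are virtually special \cite{BHW, HW2}.
\item Quasiconvex subgroups of virtually special hyperbolic groups are virtually special and separable \cite{HW1}.
\item A hyperbolic group that splits as a finite graph of groups, with quasiconvex edge groups and virtually special vertex groups, is virtually special \cite{Wise, AGM}.
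\item Let $\Ga$ be hyperbolic and virtually special, and let $P_1,\dots,P_m$ be a malnormal collection of quasiconvex subgroups. There are finite index subgroups $P_j^0<P_j$ with the following property. Suppose that $J_j<P_j^0$ is normal of finite index in $P_j$, and let $J$ be the normal closure of the $J_j$ in $\Ga$. Then $\Ga/J$ is residually finite, $J\cap P_j=J_j$, and $J$ is a free product of conjugates of the $J_j$.
\end{enumerate}
\end{thm}

Part (4) combines Wise's malnormal special quotient theorem \cite{Wise, AGM} with the Dehn filling theorems of Osin \cite{Osin} and Dahmani--Guirardel--Osin \cite[Thm.\ 7.19]{DGO}.

Let $\Ga$ be a torsion-free virtually special cocompact lattice. We use two standard facts throughout.
\begin{itemize}
\item[(S)] Suppose that a convex cocompact subgroup $\De<\Ga$ acts cocompactly on a closed set $Z\subset\Hy^n$, and let $r>0$. The elements $\ga$ with $d(Z,\ga Z)\le r$ form finitely many double cosets of $\De$. Hence there is a finite index subgroup $\Ga'\supset\De$ with $d(Z,\ga Z)>r$ for all $\ga\in\Ga'\ssm\De$.
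\item[(I)] Suppose that $A,B<\Ga$ act cocompactly on closed convex sets $Y,Z$. Then $A\cap B$ acts cocompactly on the intersection of the closed $r$-neighborhoods of $Y$ and $Z$, and its limit set is the intersection of their limit sets. If the latter is nonempty, then $Y\cap Z$ contains a complete geodesic.
\end{itemize}

\subsection{Walls}

A \emph{wall} $w$ is a partition $\partial\Hy^n=\La(w)\sqcup\Om^+(w)\sqcup\Om^-(w)$, where the \emph{sides} $\Om^\pm(w)$ are nonempty and open, and $\La(w)$ is the limit set of a convex cocompact group preserving each side. It is a \emph{$\Ga$-wall} if this group can be taken inside $\Ga$. Write $|w|$ for the closed convex hull of $\La(w)$.

Let $H^\pm(w)$ be the union of the open half-spaces bounded by round balls in $\Om^\pm(w)$. Then $\Hy^n\ssm|w|=H^+(w)\sqcup H^-(w)$, and we also call these two sets sides. The \emph{closed side} $|w|\cup H^\pm(w)$ is the convex hull of $\La(w)\cup\Om^\pm(w)$. A sphere \emph{crosses} $w$ if it meets both $\Om^+(w)$ and $\Om^-(w)$. Equivalently, its hull meets both $H^+(w)$ and $H^-(w)$. This is an open condition.

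Two $\Ga$-walls $w,w'$ with disjoint hulls are \emph{nested}: the closed side of $w'$ facing away from $|w|$ is connected and misses $|w|$, so it lies in the side of $w$ containing $|w'|$. The limit sets are disjoint by (I), so the same inclusion holds at infinity.

A \emph{$\Ga$-family} is a $\Ga$-invariant family of $\Ga$-walls with finitely many orbits. Its hulls are locally finite. A family of sets or walls is \emph{$D$-separated} if the sets or hulls are pairwise more than $D$ apart, and \emph{separated} if it is $0$-separated.

\begin{lemma}\label{lem:Fill}
Let $\Ga$ be an arithmetic lattice, $w$ a $\Ga$-wall, and $U<G(K)$ a subgroup that is dense in $G$. There are finitely many $U$-translates of $w$ such that every circle crosses a wall in their $\Ga$-orbits.
\end{lemma}

\begin{proof}
Every circle crosses some $G$-translate of $w$, hence some $U$-translate. The circles whose planes meet a compact fundamental set for $\Ga$ form a compact set. The translates are $\Ga$-walls because $G(K)$ commensurates $\Ga$.
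\end{proof}

A wall is \emph{thin} if its limit set contains no circle.

\begin{lemma}\label{lem:Porous}
Let $w$ be thin and $r>0$. There is $R$ such that every disc of radius $R$ in a plane contains a point at distance more than $r$ from $|w|$. In particular, $\La(w)$ contains no circular arc.
\end{lemma}

\begin{proof}
Otherwise arbitrarily large discs lie within $r$ of $|w|$. By cocompactness an entire plane does, and its boundary lies in $\La(w)$.
\end{proof}

\subsection{Regluing}\label{ssec:Reglue}

Let $\Theta<G(K)$ be a torsion-free cocompact lattice with a separated $\Theta$-family. Choose a closed side of each wall. If the intersection of these is nonempty, we call the choice a \emph{vertex} $v$ and the intersection its \emph{region} $Y_v$. The regions are convex, locally finite, and cover $\Hy^n$. The vertices form a tree whose edges are the walls, and adjacent regions intersect in the hull of the wall between them. By nesting, the edges crossed by a circle form a subtree.

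Thus $\Theta\backslash\Hy^n$ is made of the compact pieces $\Theta_v\backslash Y_v$, attached along the convex cores $\Theta_e\backslash|e|$. Suppose that $e$ and $e'$ are inequivalent walls, in the same such manifold or in different ones. Suppose also that some $g\in G(K)$ carries $e$ to $e'$ and conjugates the stabilizer of $e$ to that of $e'$. We can use $g$ to attach the piece on the positive side of $e$ to the piece on the negative side of $e'$, and vice versa. We call this \emph{regluing}, and we may do it for several disjoint pairs at once.

Near each core the new space is isometric to a neighborhood of the core in $\Theta_e\backslash\Hy^n$. So it is a closed hyperbolic manifold, possibly disconnected. Each component is the quotient by a lattice in $G(K)$, and again carries a separated family. This family is $D$-separated if the old ones were. Each new vertex $u$ has a \emph{chart} $\varphi_u\in G(K)$, which carries an old region, with its adjacent walls and its stabilizer, to those of $u$. The same chart serves on both sides of a wall that was not reglued.

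\subsection{Chains of convex sets}

\begin{lemma}\label{lem:Chain}
There is a constant $\kappa\ge1$ with the following property. Let $Z_0,\dots,Z_m\subset\Hy^n$ be closed convex sets such that consecutive ones intersect and $d(Z_{i-1},Z_{i+1})\ge20\kappa$. Then any geodesic segment from $Z_0$ to $Z_m$ lies within $\kappa$ of $\bigcup Z_i$ and passes within $\kappa$ of every $Z_i$.
\end{lemma}

\begin{proof}
Let $x_0\in Z_0$ and $x_{m+1}\in Z_m$ be the endpoints. For $1\le i\le m$, let $x_i$ be the point of $Z_i$ nearest to $x_{i-1}$. Any geodesic from $x_{i-1}$ to $Z_i$ passes within $1$ of $x_i$. Taking one that ends in $Z_{i-1}\cap Z_i$ gives $d(x_i,Z_{i-1})\le1$. Hence $[x_i,x_{i+1}]$ lies within $1$ of $Z_i$, and it has length at least $20\kappa-1$ for $1\le i\le m-1$. Also $[x_{i-1},x_{i+1}]$ passes within $2$ of $x_i$. A broken geodesic with long interior segments and bounded backtracking is at uniformly bounded Hausdorff distance from the geodesic joining its ends. So any large $\kappa$ works.
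\end{proof}

We take $\kappa$ so large that the convex hull of a $\kappa$-quasiconvex set lies within $2\kappa$ of it, and put $D_0=20\kappa$. The next lemma is a form of the combination theorems of Gitik and Baker--Cooper \cite{Gitik, BC}.

\begin{lemma}\label{lem:Comb}
Let $\Ga$ be a torsion-free virtually special cocompact lattice, and let $\De<\Ga$ act cocompactly on a closed convex set $Z$. Let $\calY$ be a $\De$-invariant $D_0$-separated family of $\Ga$-walls whose hulls meet $Z$, and let $T\ge D_0$. There are finite index subgroups $B_y<\Ga_y$ containing $\De_y$, depending $\De$-equivariantly on $y\in\calY$, such that
\begin{equation}\label{eq:Deep}
d(Z,bZ)>T\quad\text{for all } b\in B_y\ssm\De_y .
\end{equation}
For any such subgroups, let $\De^+=\langle\De,B_y\rangle$, and let $\Xi$ be the union of the $\De^+$-translates of $Z$ and of the hulls $|y|$. Then:
\begin{enumerate}
\item $\De^+$ is convex cocompact, and the convex hull of $\Xi$ lies within $2\kappa$ of $\Xi$;
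\item the stabilizers of $Z$ and $y$ in $\De^+$ are $\De$ and $B_y$;
\item two of the sets making up $\Xi$ are more than $T-2\kappa$ apart, unless both belong to one translate of $\{Z\}\cup\calY$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nearest point projection of $Z$ to $|y|$ lies within $1$ of $Z$, so $\De_y$ acts on it coboundedly by (I). The projection is $1$-Lipschitz and $\Ga_y$-equivariant. Applying (S) to the closure of its image gives $B_y$.

Form the graph of groups with central vertex group $\De$, outer vertex groups $B_y$, and edge groups $\De_y$. The vertices of its Bass--Serre tree index the translates of $Z$ and $|y|$, and reduced paths give chains as in Lemma \ref{lem:Chain}. So $\Xi$ is $\kappa$-quasiconvex, which gives (1). A reduced path that is not contained in the star of one translate of $Z$ passes through two consecutive translates of $Z$. These are more than $T$ apart, which gives (3). In particular, distinct vertices of the same type index disjoint sets, and (2) follows.
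\end{proof}

\section{Wall separation}\label{sec:Sep}

Throughout this section $n\ge3$ and $\Ga$ is an arithmetic lattice. Fix $\Ga$-families $\calW_1,\dots,\calW_m$, and let $E$ be a closed $\Ga$-invariant set of circles that includes every circle contained in the limit set of one of their walls. We regard the families as formally disjoint. A subfamily of $\calW_i$ is \emph{ample} if every circle outside $E$ that crosses a wall of $\calW_i$ also crosses a wall of the subfamily.

\begin{thm}[Wall Separation]\label{thm:Sep}
For every $D$ there are ample subfamilies $\calW_i'\subset\calW_i$, invariant under a finite index subgroup of $\Ga$, whose disjoint union is $D$-separated.
\end{thm}

\noindent We first prove this under an extra hypothesis.

\begin{lemma}\label{lem:Select}
Theorem \ref{thm:Sep} holds if $\Ga$ has a residually finite quotient $\Ga/J$ such that
\begin{enumerate}
\item the stabilizer of each wall has finite image, and
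\item the stabilizer of each periodic sphere that contains a circle outside $E$ has infinite image.
\end{enumerate}
\end{lemma}

\begin{proof}
After intersecting $J$ with a normal subgroup of finite index, we may assume by (S) that each $J$-orbit of walls is $D$-separated. All finite index subgroups below contain $J$. The images of the hulls in $J\backslash\Hy^n$ are compact, of diameter at most some $b$. Let $\bar d$ denote the distance between these images. Call a $J$-invariant family \emph{$T$-sparse} if $\bar d>T$ for all pairs of $J$-inequivalent members. A $D$-sparse family is then $D$-separated.

\medskip

\noindent\emph{Claim.} Let $\calR\subset\calW_i$ be invariant under a finite index subgroup $\Ga'$. There is $T$ such that, for any $T$-sparse family $\calS$, every circle outside $E$ that crosses a wall of $\calR$ crosses one at $\bar d$-distance more than $D$ from $\calS$.

\medskip

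Let $C\notin E$ cross $w\in\calR$, and let $A\supset C$ be the periodic sphere describing the closure of $\Ga'C$. Fix points $a^\pm\in A\cap\Om^\pm(w)$. By (2), there is $\ga\in\Ga'_A$ with $\bar d(w,\ga w)$ arbitrarily large. Then $\La(\ga w)$ has small diameter, so one side of $\ga w$ contains $a^+$ or $a^-$. The other side contains some point $a$ of $A$. A circle in $A$ through $a^+$, $a^-$, and $a$ crosses both $w$ and $\ga w$. This circle is a limit of translates of $C$. So $C$ itself crosses two walls of $\calR$ with $\bar d>2D+b$.

The circles outside $E$ that cross two walls of $\calR$ with $2D+b<\bar d<t$ form an open $\Ga'$-invariant set, which increases with $t$. By Theorem \ref{thm:Ratner}, one value of $t$ works for all $C$. Put $T=t+2b+2D$. If both walls of such a pair were within $D$ of $\calS$, they would be within $D$ of a single $J$-orbit in $\calS$. This would give $\bar d\le2D+b$, and the claim follows.

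\medskip

We now select walls in rounds. At each round we have a finite index subgroup $\Ga'$ and $\Ga'$-families $\calS_i,\calR_i\subset\calW_i$. The union of the $\calS_i$ is $D$-sparse, and each $\calR_i$ is ample and at $\bar d$-distance more than $D$ from that union. Start with $\calS_i=\emptyset$ and $\calR_i=\calW_i$.

By Theorem \ref{thm:Ratner}, the circles crossing no wall of $\calS_i$ are those contained in finitely many orbits of periodic spheres, which we take to be maximal. Call such a pair $(i,A)$ \emph{bad} if $A$ contains a circle outside $E$ that crosses a wall of $\calW_i$. If there is no bad pair, the $\calS_i$ are ample and we are done. Otherwise, for each orbit of bad pairs choose a representative $(i,A)$ and a wall $w\in\calR_i$ crossed by $A$. Let $T\ge D$ satisfy the claim for all the $\calR_i$.

Given a normal subgroup $\Ga''$ of finite index in $\Ga'$, form a graph whose vertices are the $\Ga''$-orbits of the triples $(i,\ga A,\ga w)$, $\ga\in\Ga'$. Join two vertices if they have representatives whose walls satisfy $\bar d\le T$. Since $\Ga'/J$ acts properly on $J\backslash\Hy^n$, the degrees are bounded independently of $\Ga''$. Partition the vertices into classes according to the $\Ga''$-orbit of $(i,\ga A)$. The size of a class is the index of the image of $\Ga'_A\cap\Ga'_w$ in the image of $\Ga'_A$ in $\Ga'/\Ga''$. By (1), (2), and residual finiteness, we can make all classes as large as we like. We can also make each $\Ga''$-orbit of walls $T$-sparse.

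When the classes are large compared to the degrees, some independent set meets every class \cite[\S5.5]{AS}. Add the walls of such a set to the corresponding $\calS_i$. They form a $T$-sparse family. Delete from each $\calR_i$ the walls within $\bar d$-distance $D$ of them. What remains is ample, by the claim. Every sphere that was bad for $i$ now crosses a wall of $\calS_i$. Hence each new bad sphere is properly contained in an old one, and the process stops after at most $n$ rounds.
\end{proof}

To find the quotient, we group the walls into larger pieces that are disjoint. Suppose that $\calX$ and $\calY$ are $D$-separated subfamilies of $\bigcup\calW_i$, invariant under a finite index subgroup $\Ga'$. Join two of their walls if the hulls meet, and call the connected components \emph{clusters}.

\begin{lemma}\label{lem:Cluster}
If $D$ is sufficiently large, depending only on the $\calW_i$, then the stabilizers of the clusters in $\Ga'$ are convex cocompact. Their limit sets are pairwise disjoint and contain no circle outside $E$.
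\end{lemma}

\begin{proof}
Take $D\ge D_0$. By Lemma \ref{lem:Chain}, the union of the hulls in a cluster is $\kappa$-quasiconvex. Its stabilizer acts on it cocompactly, so it is convex cocompact.

If the limit sets of two clusters meet, then by (I) some complete geodesic lies within $2\kappa$ of both clusters. A ball of radius $3\kappa$ meets at most one hull from $\calX$ and one from $\calY$. Therefore the whole geodesic is within $2\kappa$ of a single wall from each cluster. It then lies in both hulls, and the clusters coincide.

Let $E_R$ be the set of circles such that every disc of radius $R$ in their plane lies within $2\kappa$ of the union of two hulls from $\bigcup\calW_i$. These sets are closed, $\Ga$-invariant, and decreasing. So $E_R=E_\infty:=\bigcap_{r}E_{r}$ for some $R$. If $D>2R+4\kappa$, every circle in the limit set of a cluster belongs to $E_R$. It remains to show that $E_\infty\subset E$.

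By local finiteness, each circle in $E_\infty$ lies in the union of the limit sets of two walls. By Theorem \ref{thm:Ratner}, it lies in a periodic sphere $A$ all of whose circles are in $E_\infty$. Thus $A$ is covered by countably many limit sets, and by Baire's theorem some $\La(w)\cap A$ has interior in $A$. By (I), this is the limit set of a discrete group preserving $A$. It is therefore all of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sep}]
By (S), we may pass to a finite index subgroup for which every orbit of walls is separated. Treating each orbit as a family of its own, we may assume that each $\calW_i$ is separated. We induct on $m$.

Suppose first that the limit set of every wall lies in a member of an invariant collection $\calZ$ of pairwise disjoint closed sets, with finitely many orbits. Suppose that each member is the limit set of its stabilizer, which is convex cocompact, and contains no circle outside $E$. The stabilizers of orbit representatives form a malnormal collection, so Theorem \ref{thm:Special}(4) gives a quotient $\Ga/J$. Wall stabilizers have finite image in it. If the stabilizer of a periodic sphere $A$ has finite image, then it meets $J$ in a one-ended group. By the Kurosh subgroup theorem, this group lies in a conjugate of some $J_j$. Then $A$ lies in a member of $\calZ$, and all its circles are in $E$. So Lemma \ref{lem:Select} applies.

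If $m=1$, we can take $\calZ$ to be the limit sets of the walls. If $m>1$, apply the inductive hypothesis to $\calW_1,\dots,\calW_{m-1}$, and separately to $\calW_m$, with the separation constant of Lemma \ref{lem:Cluster}. This gives two families $\calX$ and $\calY$. Replace the $\calW_i$ by the resulting ample subfamilies, and take $\calZ$ to be the limit sets of the clusters.
\end{proof}

\noindent We now apply this to construct the walls along which we will cut.

\begin{thm}\label{thm:Thin}
There is a thin $\Ga$-wall.
\end{thm}

\begin{proof}
Choose orthogonal vectors $e_1,\dots,e_{n-1}\in L$ of positive norm, and a prime $\fq$ modulo which they are independent. Let $U<G(K)$ consist of the elements that preserve $L_\fq$ and act trivially on $L_\fq/\fq L_\fq$. It is dense in $G$, and we may assume $\Ga<U$. Say that a circle has \emph{depth $j$} if its linear span is orthogonal to some vectors $u_1\in Ue_1,\dots,u_j\in Ue_j$. This property is $U$-invariant. The $u_i$ are linearly independent and the span has dimension $3$, so no circle has depth $n-1$.

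We construct $\Ga$-walls $w_j$, $1\le j\le n-1$, such that every circle in $\La(w_j)$ has depth $j$. Then $w_{n-1}$ is thin. Let $w_1$ be the wall given by the hyperplane $e_1^\perp$.

Given $w_j$, apply Lemma \ref{lem:Fill} to it, and then Theorem \ref{thm:Sep}, taking for $E$ the circles contained in the walls. We obtain a $D$-separated family $\calX$ such that any circle crossing none of its walls has depth $j$. Do the same with the hyperplane $e_{j+1}^\perp$ to obtain $\calY$. A circle that crosses no wall of $\calX\cup\calY$ has depth $j+1$. We take $D$ large enough for Lemma \ref{lem:Cluster}, and replace $\Ga$ by a finite index subgroup preserving both families.

The limit set of a cluster is not the whole sphere, so there are infinitely many clusters. Choose two, $Z$ and $Z'$, at minimal distance. By separability, we may assume that they lie in different orbits. A cluster lies on one side of every wall that does not belong to it. By minimality, $Z$ and $Z'$ lie on the same side of every wall belonging to neither. So we can define the \emph{outer side} $O(y)\subset\partial\Hy^n$ of each wall $y$ as the side facing away from $Z$ if $y\notin Z$, and away from $Z'$ if $y\notin Z'$.

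For a cluster $Z''$, let $O(Z'')$ be the union of the outer sides of its walls. If $Z''\ne Z$ and $y\in Z$, then by nesting $O(Z'')$ lies in the side of $y$ containing $Z''$. Hence $O(Z'')$ is either contained in $O(Z)$ or disjoint from it. The first case happens only if $Z''$ is on the outer side of some wall of $Z$.

Let $\La$ be the complement of all the outer sides, and let $B<\Ga$ be the subgroup preserving the assignment $y\mapsto O(y)$. Put
\[
\Om^+=\bigcup_{b\in B}O(bZ),\qquad \Om^-=\partial\Hy^n\ssm(\La\cup\Om^+).
\]
The previous paragraph applies to every $bZ$. So each $O(Z'')$ lies in $\Om^+$ or in $\Om^-$, and both sets are open. Moreover $O(Z')\subset\Om^-$, since $Z'\ne bZ$ and $Z'$ is not on the outer side of any wall of another cluster. Thus $\La$ separates the sphere.

The hull of $\La$ misses every outer side in $\Hy^n$. If a $\Ga$-translate of this hull meets a fixed ball, then the translated assignment is determined at all but the finitely many walls whose hulls meet that ball. It follows that $B$ acts cocompactly on the hull of $\La$. So $w_{j+1}=(\La,\Om^+,\Om^-)$ is a $\Ga$-wall. A circle in $\La$ crosses no wall of $\calX\cup\calY$, and hence has depth $j+1$.
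\end{proof}

\section{Filters}\label{sec:Filter}

We begin by naming the class of manifolds in which our induction takes place. A \emph{datum} for $(V,q)$ is a tuple $\bd=(\Ga,w,B,D)$, where $\Ga$ is an arithmetic lattice, $w$ is a thin $\Ga$-wall, $B<\Ga_w$ has finite index, and $D\ge D_0$.

\begin{defn}
A \emph{$\bd$-assembly} is a torsion-free cocompact lattice $\Theta<G(K)$ with a $D$-separated $\Theta$-family, possibly empty, such that
\begin{enumerate}
\item each wall is $gw$ for some $g\in G(K)$ for which $\Theta_{gw}<gBg^{-1}$, and
\item each vertex stabilizer is conjugate in $G(K)$ to a subgroup of $\Ga$.
\end{enumerate}
We use the same word for the manifold $\Theta\backslash\Hy^n$.
\end{defn}

Assemblies are virtually special by Theorem \ref{thm:Special}. Finite covers of $\bd$-assemblies, and the components obtained by regluing them, are again $\bd$-assemblies.

Fix a prime $\fp$ and a $K$-embedding of $\overline{\Q}$ in $\overline{K}_\fp$. A lattice in $V\otimes K_\fp$ defines a norm on $\bigwedge^kV\otimes\overline{K}_\fp$, namely the largest absolute value of a coordinate in the basis induced by a basis of the lattice. Write $\|\cdot\|$ for the norm defined by $L_\fp$. A \emph{multivector} will mean a nonzero element of one of these spaces with $1\le k\le n$.

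\begin{defn}
A \emph{filter} at $\fp$ is an assembly $\Theta$ with a constant $\rho$ and an equivariant choice of a lattice in $V\otimes K_\fp$ for each vertex $u$, with norm $\|\cdot\|_u$, such that the following hold.
\begin{itemize}
\item[(F1)] No region contains a plane.
\item[(F2)] Suppose that a circle $C$ crosses an edge $e$, that $u$ is an endpoint of $e$, and that $\omega$ is a multivector. Then there is a path from $u$, leading away from $e$, whose edges are crossed by $C$ and have hulls within distance $\rho$ of $|e|$. The lattice is constant along the path until its last vertex $u'$, and $\|\omega\|_{u'}>\|\omega\|_u$.
\end{itemize}
\end{defn}

\noindent Finite index subgroups and $G(K)$-conjugates of filters are filters. The goal of this section is the following.

\begin{thm}\label{thm:Filter}
Let $n\ge3$ and let $\bd$ be a datum. For all but finitely many $\fp$, there are a finite index subgroup $\Ga'<\Ga$ and a $D$-separated $\Ga'$-family $\calW$ of $G(K)$-translates of $w$ with the following properties.
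\begin{enumerate}
\item Every circle crosses infinitely many walls of $\calW$.
\item Every $e\in\calW$ is a wall of some $\bd$-assembly $\Theta$ that is a filter at $\fp$, with $\Theta_e$ of finite index in $\Ga'_e$, such that $e$ gives a nonseparating edge of the quotient graph.
\end{enumerate}
\end{thm}

\noindent We need two lemmas.

\begin{lemma}\label{lem:Height}
If $q$ is isotropic over $K_\fp$, there is a finite set $S\subset G(K)$ such that $\max_{s\in S}\|s\omega\|>\|\omega\|$ for every multivector $\omega$.
\end{lemma}

\begin{proof}
Fix $k$ and put $L_k=\bigwedge^kL_\fp$. The intersection of the $s^{-1}L_k$ over all $s\in G(K)$ is compact. By weak approximation it is invariant under $\SO(q,K_\fp)$. A bounded orbit of a unipotent one-parameter subgroup is a point. Since $q$ is isotropic, nilpotent elements span its Lie algebra. There are no invariant vectors for $1\le k\le n$, so the intersection is zero. By compactness, a finite subintersection lies in $\fp L_k$. This inclusion of lattices persists under extension of scalars, which gives the lemma.
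\end{proof}

Let $\calW$ be a separated family of thin walls for a cocompact lattice, and let $R_0>0$. A \emph{passage} is a triple $(\Pi,x,e)$, where $\Pi$ is a plane, $x\in\Pi$, and $e\in\calW$, with the following property: on each side of $e$, the closed disc of radius $R_0$ about $x$ in $\Pi$ contains a point at distance at least $1$ from $|e|$. The space of passages is compact modulo the lattice.

\begin{lemma}\label{lem:Branch}
Suppose that $\calW$ has invariant subfamilies $\calW_s$, $s\in S$, such that every circle crosses a wall of each. One can choose $R_0$ and $R_1$ so that the following hold.
\begin{enumerate}
\item If $\partial\Pi$ crosses $e$, then $(\Pi,x,e)$ is a passage for some $x$.
\item Given a passage $(\Pi,x,e)$ and an endpoint $v$ of $e$, there are passages $(\Pi,x',e')$ with $d(x,x')\le R_1$ for three distinct edges $e'\ne e$ at $v$. For each $s$, there is also one with $e'\in\calW_s$ lying beyond $e$ on the side of $v$.
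\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Porous}, there is $R$ such that every disc of radius $R$ contains a point at distance more than $2$ from $|e|$. The centers $x\in\Pi$ for which there is such a point in $H^+(e)$ form an open set, and likewise for $H^-(e)$. These two sets cover $\Pi$. If $\partial\Pi$ crosses $e$, both are nonempty, so they intersect. With $R_0=R+1$ this proves (1), and the passage obtained remains one under small perturbations of $(\Pi,x)$.

By this stability and compactness, it suffices to prove (2) for a single passage with no bound on $R_1$. Put $C=\partial\Pi$.

Every arc of $C$ has points arbitrarily near to walls of $\calW_s$ of arbitrarily small diameter that $C$ crosses. Indeed, by compactness there is $r$ such that every disc of radius $r$ in a plane meets both sides of some wall of $\calW_s$. Only finitely many limit sets have diameter above a given bound, and they contain no arc. So we can choose a point of the given arc outside them, and use discs of radius $r$ in $\Pi$ that tend to this point.

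Apply this to a component of the intersection of $C$ with the side of $e$ containing $v$. This gives the required edges in $\calW_s$. It also gives crossed walls beyond $e$ that accumulate at a point of $\La(e)$. Each of them lies in the far closed side of a crossed edge $e'\ne e$ at $v$. At infinity, that closed side is compact and disjoint from $\La(e)$. So there are infinitely many such $e'$, and (1) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Filter}]
The form $q$ is isotropic at almost every prime. Take $S$ from Lemma \ref{lem:Height}. Passing to finite index, we may assume that $s\Ga s^{-1}$ preserves $L_\fp$ for all $s\in S$.

\medskip

\noindent\emph{Step 1: The walls.}
By Lemma \ref{lem:Fill}, choose finitely many translates $t=g_tw$ such that every circle crosses a wall in their $\Ga$-orbits. For each pair $(s,t)$, consider the family $\Ga t$ with label $(s,t,+)$ and the family $\Ga st$ with label $(s,t,-)$. Theorem \ref{thm:Sep}, with $E=\emptyset$, gives a $D$-separated family $\calW$ in which every label occurs. For each $s$, every circle crosses a wall of the subfamily $\calW_s$ with labels $(s,\cdot,+)$. Let $R_0,R_1$ be as in Lemma \ref{lem:Branch}. Iterating that lemma gives (1).

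Put $B^0_{s,t}=\Ga_t\cap s^{-1}\Ga s\cap g_tBg_t^{-1}$. By separability, there is a normal subgroup $\Ga_1$ of finite index in $\Ga$ that preserves $\calW$ and its labels, with
\[
\Ga_1\cap\Ga_t<B^0_{s,t},\qquad \Ga_1\cap\Ga_{st}<sB^0_{s,t}s^{-1}.
\]
We may also assume that distinct walls whose hulls meet a common ball of radius $R_0+R_1$ are $\Ga_1$-inequivalent.

Choose representatives $\ga t$ and $\ga st$, with $\ga\in\Ga$, for the $\Ga_1$-orbits in $\calW$. Their stabilizers form a malnormal collection. Choose sufficiently deep normal subgroups $B_{s,t}$ of finite index in $B^0_{s,t}$. Apply Theorem \ref{thm:Special}(4) to the subgroups $\ga B_{s,t}\ga^{-1}$ and $\ga sB_{s,t}s^{-1}\ga^{-1}$, and pass to a finite quotient in which the finite images of the stabilizers inject. Its kernel $\Ga'$ has the following property. Each wall with label $(s,t,+)$ can be written as $\ga t$ with stabilizer $\ga B_{s,t}\ga^{-1}$, and each wall with label $(s,t,-)$ as $\ga'st$ with stabilizer $\ga'sB_{s,t}s^{-1}\ga'^{-1}$, where $\ga,\ga'\in\Ga$. So any two such walls can be reglued using $\ga's\ga^{-1}$.

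\medskip

\noindent\emph{Step 2: Tests.}
Let $X$ be the quotient of the tree of $\calW$ by $\Ga'$, and let $m$ be a large integer. The constants $c,c_1,c_2,\ell,\nu$ below do not depend on $m$.

Start with a passage $(\Pi,x,e)$, an endpoint $v$ of $e$, and $s\in S$. Applying Lemma \ref{lem:Branch}(2) $m$ times gives a ternary tree of depth $m$ rooted at $v$. Beyond each of its $3^m$ outermost edges, attach the path ending in the edge of $\calW_s$ given by the lemma. These \emph{tails} are disjoint. The hulls along a tail meet a ball of radius $R_0+R_1$, so its length is at most some $\ell$. Call the resulting tree an \emph{$s$-test}. Its adjacent edges are $\Ga'$-inequivalent, so it immerses in $X$. All its hulls are within $\rho=(m+2)(R_0+R_1)$ of $|e|$.

Suppose another plane passes at distance less than $1$ from each point of the disc of radius $\rho$ about $x$ in $\Pi$. Then its boundary also crosses every edge of the test. By compactness of the space of passages, a net of size exponential in $m$ therefore suffices. That is, we can choose at most $e^{cm}$ tests modulo $\Ga'$ with the following property. Whenever a circle crosses $e$, for each endpoint $v$ and each $s$, it crosses all the edges of a chosen $s$-test rooted at $v$ and leading away from $e$.

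\medskip

\noindent\emph{Step 3: Choosing the walls to reglue.}
Let $\widetilde X$ be a finite cover of $X$ whose girth is so large that all lifts of tests embed. It corresponds to a finite index subgroup of $\Ga'$ with the same wall stabilizers. Take two copies of $\widetilde X$. For each pair of edges of $X$ with labels $(s,t,+)$ and $(s,t,-)$, match the lifts of the first in each copy bijectively with the lifts of the second in the other copy. Call the matched pairs \emph{candidates}. Each edge belongs to at least one candidate and to at most $\nu$, the number of edges of $X$. Two edges of the same copy never share a candidate.

Choose each candidate independently with probability $\epsilon=(3/5)^m$, and call the edges of the chosen candidates \emph{active}. There are two kinds of bad events.
\begin{itemize}
\item[(A)] Two given distinct candidates that contain equal or adjacent edges are both chosen.
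\item[(B)] For a given lifted $s$-test, no event (A) occurs among the candidates meeting it, and yet it contains no path from the root whose last edge is an active edge of $\calW_s$ and whose other edges are inactive.
\end{itemize}
An event (A) has probability $\epsilon^2$. For (B), first reveal the candidates that meet the ternary tree. If no event (A) occurs among them, at most one of any three sibling edges is active. So at least $2^m$ tails are joined to the root by inactive edges. Each of these completes the required path independently, with probability at least $\epsilon(1-\epsilon)^{\nu\ell}\ge\epsilon/2$. Hence an event (B) has probability at most $\exp(-\tfrac12(6/5)^m)$.

After enlarging $c$, each candidate is involved in at most $c_1$ events (A) and at most $e^{cm}$ events (B). Each event (B) involves at most $c_23^m$ candidates. Give the two kinds of events the weights $x_A=2\epsilon^2$ and $x_B=e^{-(c+2)m}$. The Lov\'asz local lemma \cite[Lem.\ 5.1.1]{AS} applies if
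\begin{align*}
\epsilon^2&\le x_A(1-x_A)^{2c_1}(1-x_B)^{2e^{cm}},\\
\exp\big(-\tfrac12(6/5)^m\big)&\le x_B(1-x_A)^{c_1c_23^m}(1-x_B)^{c_23^me^{cm}}.
\end{align*}
The first inequality clearly holds for large $m$. The right side of the second is at least $\exp(-O((27/25)^m))$, and $27/25<6/5$, so it holds too. Thus there is a choice for which no bad event occurs. The chosen candidates are disjoint, and we reglue along them.

\medskip

\noindent\emph{Step 4: The result is a filter.}
Each component is a $\bd$-assembly. Give the vertex $u$ the lattice $\varphi_uL_\fp$, so that $\|\omega\|_u=\|\varphi_u^{-1}\omega\|$. This is well defined and equivariant, since $\Ga$ preserves $L_\fp$. Condition (F1) holds because the regions are those of $\calW$.

For (F2), we may assume that $\varphi_u=1$. Choose $s$ with $\|s\omega\|>\|\omega\|$, and an $s$-test whose edges $C$ crosses. It contains a path of inactive edges followed by an active edge $\ga t$ of $\calW_s$. The chart is unchanged along the inactive edges, and at the last vertex $u'$ it is $\ga s^{-1}\ga'^{-1}$. Therefore
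\[
\|\omega\|_{u'}=\|\ga'(s\ga^{-1}s^{-1})s\omega\|=\|s\omega\|>\|\omega\|_u .
\]

Every $e\in\calW$ is a wall of a conjugate $\Theta$ of one of these filters. It remains to make it nonseparating. The stabilizer of each endpoint of $e$ has a larger limit set than $\Theta_e$, so it contains an element moving $e$. Pass to a normal subgroup of finite index for which these two translates are inequivalent to $e$. The lifts of the edge $e$ to the new quotient graph are permuted transitively. If one were separating, all would be, and collapsing the other edges would give a finite tree with no leaf. This is absurd, which proves (2).
\end{proof}

\section{Embedding assemblies, and proofs of the main theorems}\label{sec:Proofs}

\noindent All the theorems of the introduction follow from the next proposition. Its output is of the same kind as its input, which is what allows us to iterate it.

\begin{prop}\label{prop:Embed}
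Let $n\ge3$, let $\bd$ be a datum for $V$, and let $W_1,\dots,W_r$ be $K$-subspaces of signature $(k_i,1)$ with $2\le k_i\le n-1$. For all but finitely many $\fp$, there are data $\bd_i$ for $W_i$ with the following property. Given any $\bd_i$-assemblies $N_i$, there is a $\bd$-assembly $M$ such that
\begin{enumerate}
\item the $N_i$ embed in $M$ as disjoint geodesic submanifolds,
\item every geodesic submanifold of $M$ is contained in one of the $N_i$, and
\item $\pi_1(M)$ is unbounded in $\SO(q,K_\fp)$.
\end{enumerate}
\end{prop}

\subsection{The construction}

Write $\bd=(\Ga,w,B,D)$, and take $\Ga'$ and $\calW$ from Theorem \ref{thm:Filter}. By separability, there is a normal subgroup $\Ga_*$ of finite index in $\Ga'$ such that, for each $e\in\calW$, the group $(\Ga_*)_e$ is contained in a filter as in Theorem \ref{thm:Filter}(2).

\medskip

\noindent\emph{Constants.}
By Theorem \ref{thm:Filter}(1) and compactness, there is $R$ such that every disc of radius $R$ in a plane meets both sides of two distinct walls of $\calW$. Choose $a\ge R$ so that a ball of radius $R$ whose center is more than $a$ from a closed convex set projects to that set with diameter less than $1$. Put $R'=a+D+2\kappa$. Let $R''$ be the radius given by Lemma \ref{lem:Porous} for $w$ and $R'$, and put
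\[
D'=100(R'+R'').
\]
None of these constants depends on the $N_i$.

\medskip

\noindent\emph{The data $\bd_i$.}
Choose a $G(K)$-translate $w_i=g_iw$ crossed by $\partial\Hy_{W_i}$, and let $c_i$ be the partition it induces on that sphere. Put
\[
\Ga_i=\Ga_*\cap G_{W_i},\qquad C_i=\Ga_i\cap g_iBg_i^{-1}.
\]
By (I), the group $C_i$ is convex cocompact with limit set $\La(w_i)\cap\partial\Hy_{W_i}$. So $c_i$ is a thin $\Ga_i$-wall. Also by (I), there is $\beta$ such that every point within $1$ of both $|w_i|$ and $\Hy_{W_i}$ is within $\beta$ of $|c_i|$. Set $\bd_i=(\Ga_i,c_i,C_i,D'+2\beta)$.

\medskip

\noindent\emph{Extending the walls of $N_i$.}
Let $N_i=\Theta\backslash\Hy_{W_i}$ be a $\bd_i$-assembly, with regions $P_v$. For a representative $c=gc_i$ of each orbit of walls, where $g\in G_{W_i}(K)$ and $\Theta_c<gC_ig^{-1}$, put $\hat c=gw_i$. This wall is preserved by $\Theta_c$, so $c\mapsto\hat c$ extends equivariantly. We call the walls $\hat c$, and their translates below, \emph{seams}. The projection of $|\hat c|$ to $\Hy_{W_i}$ lies within $\beta$ of $|c|$. Hence the walls $\hat c$ are $D'$-separated. If $c$ is adjacent to $v$, then $P_v$ lies in the corresponding closed side of $\hat c$.

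Assign to each vertex $v$, equivariantly, a $G_{W_i}(K)$-conjugate $\Ga^v$ of $\Ga_*$ that contains $\Theta_v$. For an edge $c=gc_i$ with endpoints $v,v'$, choose equivariantly a finite index subgroup
\[
B_c<\Ga^v\cap\Ga^{v'}\cap(gg_i)B(gg_i)^{-1}
\]
that contains $\Theta_c$ and satisfies
\begin{equation}\label{eq:Planes}
d(\Hy_{W_i},b\,\Hy_{W_i})>D'\quad\text{for all } b\in B_c\ssm\Theta_c .
\end{equation}
This is possible by (S), because the projection of $\Hy_{W_i}$ to $|\hat c|$ lies within $\beta$ of $|c|$.

\medskip

\noindent\emph{One arithmetic manifold containing all the pieces.}
From now on, $v$ runs over representatives of the vertex orbits of all the $N_i$. Apply Lemma \ref{lem:Comb} to $\Theta_v$, the region $P_v$, the adjacent seams, and the groups $B_c$. Condition \eqref{eq:Deep} holds with $T=D'$ by \eqref{eq:Planes}. We obtain a group $\De_v<\Ga^v$ and a set $\Xi_v$, made of seams and of translates of $P_v$, which we call \emph{pieces}. After conjugating, we may assume that $\De_v<\Ga_*$. Let $Z_v$ be the closed $D$-neighborhood of the convex hull of $\Xi_v$. It lies within $D+2\kappa$ of $\Xi_v$.

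To keep the $N_i$ in one component, we will need a path leaving $Z_v$. The set $P_v$ is connected and is not contained in the $D'/2$-neighborhood of a single seam. So it has a point at distance at least $D'/2$ from all adjacent seams. Move from there a distance $D'/4$ orthogonally to $\Hy_{W_i}$. We meet no seam, and we end in a half-space disjoint from $Z_v$. By Lemma \ref{lem:Porous} and the separation of $\calW$, we can continue within this half-space to a point $x_v$ at distance more than $2\kappa$ from $Z_v$ and from every hull of $\calW$.

Now apply Lemma \ref{lem:Comb} again, to $\De_v$, the set $Z_v$, and the walls of $\calW$ whose hulls meet $Z_v$. Take $T>2D'$ so large that the other translates of $Z_v$ are far from the path just chosen. We obtain $\De_v^+$ and $\Xi_v^+$. The point $x_v$ lies outside the convex hull of $\Xi_v^+$. So the path extends, still meeting no seam, to a point of the domain of discontinuity of $\De_v^+$.

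Use Klein's combination theorem \cite{Maskit} with small balls about these endpoints. After conjugation by suitable elements of $\Ga_*$, the groups $\De_v^+$ generate a convex cocompact free product. The translates of the sets $\Xi_v^+$ under it are more than $D'$ apart, and the $P_v$ are joined to one another by paths that meet no seam. By (S), these properties persist in a finite index subgroup $\widehat\Ga<\Ga_*$, in which the stabilizer of $\Xi_v^+$ is still $\De_v^+$.

Call a wall of $\calW$ \emph{deleted} if its hull meets a $\widehat\Ga$-translate of some $Z_v$, and a \emph{gate} otherwise. The gates and seams together form a $D$-separated $\widehat\Ga$-family. By Lemma \ref{lem:Comb}(3):
\begin{itemize}
\item[($*$)] two deleted walls within $2R$ of each other meet a common translate of some $Z_v$.
\end{itemize}

\medskip

\noindent\emph{Regluing.}
Each orbit of edges $c$ of $N_i$ has two ends. It therefore gives two orbits of seams in $\widehat\Ga\backslash\Hy^n$, each a copy of $\hat c$ with stabilizer $B_c$. Reglue these two along each other.

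For each orbit of gates $e$, take a filter containing $\widehat\Ga_e$. By (S), it has a finite index subgroup in which the stabilizer of $e$ is exactly $\widehat\Ga_e$ and the orbit of $e$ is $(\rho+D')$-separated. Reglue this filter to $\widehat\Ga\backslash\Hy^n$ along $e$. We continue to call the resulting walls gates.

The wall $e$ is still nonseparating in the cover of the filter, because its class in $H_{n-1}$ maps to a nonzero multiple of the class below. So the two sides of each gate remain connected through its filter. Hence all the $P_v$ lie in one component $M$ of the reglued manifold. This is a $\bd$-assembly. Its tree has \emph{arithmetic vertices}, which come from $\widehat\Ga$, and \emph{filter vertices}.

\subsection{Proof of Proposition \ref{prop:Embed}}

In $M$, the pieces $P_v$ are attached across the seams exactly as they were in $N_i$. So we have totally geodesic immersions $N_i\to M$. The next lemma implies (1).

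\begin{lemma}\label{lem:Apart}
In the universal cover of $M$, the lifts of the $N_i$ are $D'/4$-separated, and so are the seams.
\end{lemma}

\begin{proof}
Consider a geodesic segment of length at most $D'/4$ joining two arithmetic regions. It cannot pass through a filter from one gate to another, and it meets at most one seam. Within one region, distinct pieces and distinct seams are more than $D'-2\kappa$ apart by Lemma \ref{lem:Comb}. This settles the case of seams, and the case of two pieces in the same region.

Suppose the segment joins pieces on opposite sides of a seam $\hat c$. By Lemma \ref{lem:Comb}(3), both pieces are adjacent to $\hat c$. They lie in subspaces $b\,\Hy_{W_i}$ and $b'\,\Hy_{W_i}$ with $b,b'\in B_c$. By \eqref{eq:Planes} we have $b\Theta_c=b'\Theta_c$, so they are adjacent pieces of the same lift.
\end{proof}

\begin{lemma}\label{lem:Trap}
Let $\Pi$ be a plane in the universal cover of $M$ whose boundary crosses no edge adjacent to a filter vertex. Then $\Pi$ lies in a lift of some $N_i$.
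\end{lemma}

\begin{proof}
The plane lies in a closed side of each edge adjacent to a filter vertex. By (F1), it therefore lies in a union of arithmetic regions joined along seams.

We claim that every $x\in\Pi$ is within $R'$ of a seam or of a lift of some $N_i$. Let $Q\subset\Pi$ be the disc of radius $R$ about $x$. We may assume that $Q$ meets no seam, so that it lies in one region. Use the chart of this region to view $Q$ in the universal cover of $\widehat\Ga\backslash\Hy^n$. There $Q$ meets both sides of two distinct walls $y,y'\in\calW$. These are not gates, so by ($*$) their hulls meet a common translate $Z$ of some $Z_v$.

Each of $|y|$ and $|y'|$ contains a geodesic from $Q$ to $Z$. If $d(x,Z)>a$, both geodesics pass within $2$ of the projection of $x$ to $Z$. This contradicts the separation of $\calW$. So $d(x,Z)\le a$, and a segment of length at most $R'$ joins $x$ to a piece or seam in $Z$.

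The set $Q\cup|y|\cup Z$ lies in one closed side of every gate. By convexity, so does the segment. The segment therefore stays in the region of $x$ until it meets a seam or a piece. That part of it is also present in the universal cover of $M$, which proves the claim.

By Lemma \ref{lem:Apart}, at most one seam is within $R'$ of a given disc of radius $R''$ in $\Pi$. By the choice of $R''$, the disc then contains a point farther than $R'$ from all seams. This point is within $R'$ of a lift of some $N_i$. Thus all of $\Pi$ is within $R'+R''$ of the lifts. Since $\Pi$ is connected, Lemma \ref{lem:Apart} shows that it is within $R'+R''$ of a single lift. Hence it is contained in that lift.
\end{proof}

\begin{lemma}\label{lem:Climb}
Let $C$ be a circle and $\omega$ a multivector. Among the filter vertices $u$ of $M$ that are adjacent to an edge crossed by $C$, the function $\|\omega\|_u$ attains no maximum.
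\end{lemma}

Here the lattices at the filter vertices are transported by the charts, so they are $\pi_1(M)$-equivariant.

\begin{proof}
Let $u$ be such a vertex, and take the path given by (F2) in the filter from which $u$ came. If the path contains no gate, then it is present in the tree of $M$, and it ends at a vertex where the norm is larger.

Otherwise, let $e'$ be the first gate on the path and $u'$ the vertex just before it. Then $\|\omega\|_{u'}=\|\omega\|_u$. Apply (F2) to $e'$ and $u'$. The new path leads away from $e'$, and its hulls are within $\rho$ of $|e'|$. So it contains no gate, and we conclude as before.
\end{proof}

Now let $A$ be a lift to $\Hy^n$ of a geodesic submanifold of $M$, and let $\Phi<\pi_1(M)$ be its stabilizer. The linear span of $A$ is spanned by the attracting fixed vectors of elements of $\Phi<G(K)$. It is therefore defined over $\overline{\Q}$. Let $\omega$ be a generator of its top exterior power with algebraic coordinates. This is a multivector, and $\Phi$ fixes it up to sign.

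Consider the filter vertices adjacent to an edge that is crossed by some circle in $\partial A$. Their regions meet $A$, so they form finitely many $\Phi$-orbits, and $\|\omega\|_u$ is constant on each orbit. If there were any such vertex, the norm would attain a maximum, contrary to Lemma \ref{lem:Climb}. So Lemma \ref{lem:Trap} applies to every plane in $A$. Since the lifts of the $N_i$ are separated, $A$ lies in one of them. This proves (2).

Finally, not every plane lies in a lift of some $N_i$. By Lemma \ref{lem:Trap}, some circle crosses an edge adjacent to a filter vertex. For a nonzero $\omega\in V$, the norms $\|\omega\|_u$ lie in a discrete subgroup of $\R_{>0}$. By Lemma \ref{lem:Climb} they are unbounded. There are finitely many orbits of vertices, so (3) follows. This completes the proof of Proposition \ref{prop:Embed}. \qed

\subsection{The main theorems}

First note that varying $\fp$ in Proposition \ref{prop:Embed} gives infinitely many commensurability classes. Suppose an isometry conjugates one lattice in $G(K)$ to a group commensurable with another. By Zariski density, it induces an automorphism of $\SO(q)$ defined over $K$. So the set of primes at which a lattice in $G(K)$ is unbounded is a commensurability invariant. This set is finite, since the lattice is finitely generated, and by (3) it contains $\fp$.

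\begin{proof}[Proof of Theorem \ref{thm:Arith}]
A datum $\bd$ exists by Theorem \ref{thm:Thin}. The manifold $\Ga_i\backslash\Hy_{W_i}$, with no walls, is a $\bd_i$-assembly. Apply Proposition \ref{prop:Embed} to these manifolds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
We show by induction on $n\ge2$ that, for every admissible space, every datum $\bd$, and every $n$-forest $F$, some $\bd$-assembly realizes $F$ by embedded submanifolds that are nested or disjoint. If $n=2$, then $F$ is empty and $\Ga\backslash\Hy^2$ will do.

If $n\ge3$, let $f_1,\dots,f_r$ be the maximal elements of $F$, where possibly $r=0$. Choose $K$-subspaces $W_i$ of signature $(\dim f_i,1)$, and let $\bd_i$ be given by Proposition \ref{prop:Embed}. The elements strictly below $f_i$ form a $(\dim f_i)$-forest. By induction, it is realized by a $\bd_i$-assembly $N_i$. The geodesic submanifolds of the resulting manifold $M$ are the $N_i$ and their own geodesic submanifolds, so $M$ realizes $F$. A datum exists by Theorem \ref{thm:Thin}, and we may vary $\fp$ at the last step.
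\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Count}]
Apply Theorem \ref{thm:Main} to the form $x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$ over $\Q(\sqrt2)$, and to the forest with $a_k$ elements of dimension $k$, no two of which are comparable.
\end{proof}

\section{Examples}\label{sec:Exs}

\noindent We end with three instances of Theorem \ref{thm:Main}. By Theorem \ref{thm:Ratner}, the forest also determines the closure of every immersed plane in these manifolds. It is the smallest of the finitely many geodesic submanifolds containing the plane, or the whole manifold if there is none.

\begin{ex}
Take $F$ to be a chain with one element of each dimension. We obtain a flag $M^2\subset M^3\subset\dots\subset M^n$ of hyperbolic manifolds in which the only geodesic submanifolds of $M^k$ are $M^2,\dots,M^{k-1}$.
\end{ex}

\begin{ex}
Let $n\ge4$, and take $F$ to be a single element of dimension $n-1$. Then $M$ has one geodesic submanifold, an embedded hypersurface $N$. It is not arithmetic, since its fundamental group lies in $G_W(K)$ and is unbounded at a prime. Thus a hyperbolic manifold can contain a geodesic hypersurface but no arithmetic geodesic submanifold. Cutting along $N$ gives a compact manifold with totally geodesic boundary in which the only complete planes are those in the boundary.
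\end{ex}

\begin{ex}
Let $n\ge4$, and take any $F$ with no element of dimension $n-1$. Then $M$ is non-arithmetic and has no geodesic hypersurface, a possibility raised in \cite[\S1]{FLMS}. Its maximal geodesic submanifolds can have any prescribed codimensions from $2$ to $n-2$. Having a geodesic hypersurface is a commensurability invariant. So $M$ is not commensurable with a hybrid, an inbred manifold, or a reflection orbifold.
\end{ex}

\end{document}
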